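\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\DL}{\langle D\rangle_{\Lambda}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\one}[1]{\mathbf{1}_{#1}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Quintic waves on waveguides]
{Large data scattering for the quintic wave equation on flat and non flat waveguides}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the defocusing equation
\begin{equation*}
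  u_{tt}-\Delta u+m^{2}u+u^{5}=0
\end{equation*}
with Dirichlet conditions on waveguides with one unbounded direction. On a wire $\R\times Y$, where $Y$ is any smooth bounded plane domain or compact surface, the equation is both energy critical and mass critical. We prove that every solution of finite energy is global and scatters, with a spacetime bound in terms of its energy. The main step is a scattering theorem for a system of infinitely many Schr\"odinger equations with different masses, which needs no information on the resonances among the eigenvalues of $Y$. As a consequence we obtain large data scattering on every smooth planar waveguide which has straight ends and is repulsive in the sense of D'Ancona and Racke.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

By a \emph{wire} we mean a product $\Omega=\R_{x}\times Y$, whose cross section $Y$ is a smooth bounded plane domain or, more generally, a compact connected Riemannian surface with smooth, possibly empty, boundary. Dirichlet conditions are always understood. We fix $m\ge0$, with $m>0$ if $\partial Y=\emptyset$, and we set
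\begin{equation*}
  D=-i\partial_{x},\qquad \Lambda=(m^{2}-\Delta_{Y})^{1/2},\qquad \DL=(D^{2}+\Lambda^{2})^{1/2}.
\end{equation*}
Let $\phi_{j}$ be a real orthonormal basis of eigenfunctions of $\Lambda$, with eigenvalues $0<\lambda_{1}\le\lambda_{2}\le\dots$. The modes $u_{j}$ of a linear wave $u=\sum u_{j}(t,x)\phi_{j}(y)$ solve Klein-Gordon equations on the line, with dispersion relations $\omega_{j}(\xi)=(\xi^{2}+\lambda_{j}^{2})^{1/2}$. We ask whether this weak dispersion is enough to make all real solutions of
\begin{equation}\label{eq:NLW}
  u_{tt}-\Delta u+m^{2}u+u^{5}=0
\end{equation}
with finite energy
\begin{equation*}
  E(u)=\int_{\Omega}\frac12\left(u_{t}^{2}+|\nabla u|^{2}+m^{2}u^{2}\right)+\frac16u^{6}
\end{equation*}
\emph{scatter}, that is, approach linear waves in the energy norm as $t\to\pm\infty$.

For small, smooth and localized data, nonlinear waves on flat waveguides were studied by Lesky and Racke \cite{LR} and by Metcalfe, Sogge and Stewart \cite{MSS}. Hari and Visciglia \cite{HV} proved that solutions of \eqref{eq:NLW} with small energy scatter when $Y$ is a closed surface, and left the large data problem open. Forcella and Hari \cite{FH} treated large data on $\R^{d}\times\mathbb{T}$, for powers strictly between the mass critical and the energy critical one. On a wire there is no such power: both critical powers are equal to $5$, as the next two examples show.

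\begin{example}\label{exa:small}
A solution $u=\tau^{-1/2}\widetilde u(t/\tau,x/\tau,y/\tau)$ with $\tau\ll1$ has energy of order one, and $\widetilde u$ approximately solves the energy critical wave equation on $\R^{3}$ or on a half space. There all solutions are global and scatter \cite{ShS,BS,BG}. On smooth domains, global existence is due to Burq, Lebeau and Planchon \cite{BLP}. Scattering is known outside star shaped obstacles \cite{BSS}, and has recently been studied outside weakly trapping ones \cite{LL}.
\end{example}

\begin{example}\label{exa:large}
A solution $u=\delta^{1/2}\Re\, e^{-it\Lambda}\Lambda^{-1}W(\delta^{2}t,\delta x)$, with $\delta\ll1$ and $W$ valued in $L^{2}(Y)$, also has energy of order one. Formally $W$ solves the \emph{resonant system}
\begin{equation}\label{eq:RS}
  iW_{t}=\frac{D^{2}}{2\Lambda}W+\NN(W),\qquad
  \NN(w)=\Av_{\theta}\ e^{i\theta\Lambda}\left(\Re\, e^{-i\theta\Lambda}\Lambda^{-1}w\right)^{5},
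\end{equation}
where $\Av_{\theta}=\lim_{T\to\infty}T^{-1}\int_{0}^{T}d\theta$. With a single mode this is the mass critical Schr\"odinger equation on the line, for which scattering is Dodson's theorem \cite{D16}; see \cite{KSV,IIO} for the use of this limit in the Klein-Gordon theory. For the quintic Schr\"odinger equation on $\R\times\mathbb{T}^{2}$, a resonant system was introduced by Hani and Pausader \cite{HP} and shown to scatter by Cheng, Guo and Zhao \cite{CGZ}. There, as in the recent work \cite{W} on finite cubic systems in the plane, all components have the same dispersion. In \eqref{eq:RS} the masses $\lambda_{j}$ are different and unbounded, and the coupling depends on the relations $\pm\lambda_{j_{1}}\pm\dots\pm\lambda_{j_{6}}=0$, which are unknown for a general $Y$.
\end{example}

When the waveguide is not a product, the Laplacian may have eigenvalues, and a geometric assumption is needed. D'Ancona and Racke \cite{DR} introduced the following one, and proposed the nonlinear theory on such domains as the next problem. We state it in the case that we shall treat.

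\begin{definition}\label{def:rep}
A connected open set $\Omega\subset\R_{x}\times\R_{y}$ with smooth boundary and exterior normal $\nu$ is \emph{repulsive} if $x\nu_{x}\le0$ on $\partial\Omega$. It has \emph{straight ends} if, for some $M$, the set $\Omega\cap\{|x|\le M\}$ is bounded and $\Omega\cap\{|x|\ge M\}$ is a finite union of horizontal half strips.
\end{definition}

This allows for necks, obstacles and branching. The estimates of \cite{DR} concern three or more unbounded directions. For one unbounded direction, resolvent estimates and the decay of linear waves were obtained by Christiansen and Datchev \cite{CD}.

\begin{remark}\label{rem:trap}
Repulsive waveguides have trapped rays. Already in the flat case, the wave with datum $g(x)\phi_{j}(y)$ stays near $x=0$ for a time of order $\lambda_{j}$. Hence the time integral of the full local energy cannot be bounded by the energy. A bound of this kind is stated for the wave flow in the arXiv version of \cite{DR}; we do not use it.
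\end{remark}

Our results are the following.

\subsection*{Scattering on wires}
For every cross section $Y$, all solutions of \eqref{eq:NLW} with data in $H^{1}_{0}\times L^{2}$ are global, scatter, and satisfy
\begin{equation}\label{eq:main}
  \|u\|_{L^{5}(\R;L^{10}(\Omega))}\le C(E(u))
\end{equation}
(see Theorem \ref{the:wire}). This settles the large data problem of \cite{HV} for the defocusing equation on $\R\times Y$, and covers the pure wave equation in any smooth cylindrical pipe of $\R^{3}$. The proof is by induction on the energy. Following Bourgain \cite{B99} and Nakanishi \cite{N1,N2}, we look at the shortest scale of concentration and remove a dispersed wave; only weak limits are needed, and no profile decomposition.

\subsection*{Scattering for the resonant system}
All solutions of \eqref{eq:RS} with data in $L^{2}(\R\times Y)$ are global and scatter (see Theorem \ref{the:RS}). The scheme is Dodson's: a minimal solution as in \cite{KM,TVZ}, an estimate over long time intervals, and a truncated interaction Morawetz inequality \cite{CKSTT,PV}. The different masses cause two difficulties. First, slow heavy modes can generate fast light ones, so that the usual arguments on frequency supports fail. We replace them by the pointwise inequality \eqref{eq:null} and by a smoothing estimate whose weight is built from the solution (Section \ref{sec:smoo}). Second, the term of the Morawetz identity containing the third derivative of the weight loses its sign. For this we borrow the slowly varying scale that Dodson used for the focusing equation \cite{D15}.

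\subsection*{Scattering on repulsive waveguides}
Estimate \eqref{eq:main} and scattering hold on every repulsive planar waveguide with straight ends (see Theorem \ref{the:rep}). Here the equation is mass critical and energy subcritical. We are not aware of an earlier large data scattering result on a non flat waveguide.

\bigskip

We do not treat non flat wires in $\R^{3}$. For them we do not know whether even the linear $L^{5}L^{10}$ estimate holds globally in time.

\section{Strichartz estimates and concentration}\label{sec:str}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^{2}$ norm and product in the space variables, and we fix an even cutoff $\chi\in C^{\infty}_{c}(-2,2)$ equal to $1$ on $[-1,1]$. Constants may depend on the domain and on $m$. For a selfadjoint operator $B$ and an interval $I$, let
\begin{equation*}
  \|w\|_{X(I)}=\sup_{I}\|w(t)\|+\|(i\partial_{t}-B)w\|_{L^{1}(I;L^{2})};
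\end{equation*}
the operator will be clear from the context. By Duhamel's formula and Minkowski's inequality, linear and bilinear spacetime estimates for $e^{-itB}f$ extend to $X$. For the same reason $\sum\|P_{n}w\|_{X}^{2}\lesssim\|w\|_{X}^{2}$ if the $P_{n}$ commute with $B$ and $\sum\|P_{n}f\|^{2}\lesssim\|f\|^{2}$.

We begin with some standard facts on the line, for $B=\omega(D)$ with $\omega$ smooth and strictly convex. On a frequency interval where $\omega''\ge1/b$, van der Corput's lemma bounds the kernel of $e^{-itB}$ by $C(b/|t|)^{1/2}$. For $w$ with frequencies in this interval, the $TT^{*}$ argument gives
\begin{equation}\label{eq:str1}
  \|w\|_{L^{q}_{t}L^{r}_{x}}\lesssim b^{1/q}\|w\|_{X},\qquad \frac2q+\frac1r=\frac12,
\end{equation}
and by Young's inequality in Lorentz spaces $L^{4}_{t}L^{\infty}_{x}$ can be replaced by $L^{4,2}_{t}L^{\infty}_{x}$. Plancherel's theorem and a change of variables give
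\begin{equation}\label{eq:bil}
  \|w\|_{L^{\infty}_{x}L^{2}_{t}}\lesssim d^{-1/2}\|w\|_{X},\qquad
  \|w\widetilde w\|_{L^{2}_{t,x}}\lesssim d^{-1/2}\|w\|_{X}\|\widetilde w\|_{X}.
\end{equation}
The first estimate holds if $|\omega'|\ge d$ on the frequencies of $w$. The second holds, also for two different symbols, if the velocities $\omega'(\xi)$ and $\widetilde\omega'(\eta)$ range in intervals at distance $d$. Finally, if the Fourier transforms of functions $f_{n}$ in one variable are supported in intervals of equal length with bounded overlap, interpolation between $L^{2}$ and $L^{\infty}$ gives (see \cite{TVV})
\begin{equation}\label{eq:orth}
  \Big\|\sum f_{n}\Big\|_{L^{p}}\lesssim\Big(\sum\|f_{n}\|_{L^{p}}^{p'}\Big)^{1/p'},\qquad p\ge2.
\end{equation}

The next lemma is a variant of the refined Strichartz estimates of \cite{B98,CK07}. Fix $0\le\psi\in C^{\infty}_{c}(-1,1)$ with $\sum_{n}\psi(\xi-n)=1$.

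\begin{lemma}\label{lem:inv1}
Assume that $w$ has frequencies in an interval where $\omega''\sim1$, and that $\|w\|_{X(I)}\lesssim1\lesssim\|w\|_{L^{5}(I;L^{10})}$. Then there are $t_{0}\in I$, $x_{0},\xi_{0}\in\R$ and $\delta>0$ such that
\begin{equation*}
  \delta^{2}|I|\gtrsim1,\qquad |\psi((D-\xi_{0})/\delta)w(t_{0},x_{0})|\gtrsim\delta^{1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $E_{\alpha}=\{|w|>\alpha\}\subset I\times\R$ and $A=\sup\alpha^{6}|E_{\alpha}|$. For dyadic $a$, let $T_{a}$ be the set of times with $a<\|w(t)\|_{L^{\infty}}\le2a$. Then $\int_{T_{a}}\int|w|^{10}\lesssim Aa^{4}$, whence
\begin{equation*}
  1\lesssim\|w\|_{L^{5}L^{10}}^{5}\lesssim A^{1/2}\sum_{a}a^{2}|T_{a}|^{1/2}\lesssim A^{1/2}\|w\|^{2}_{L^{4,2}L^{\infty}}\lesssim A^{1/2}.
\end{equation*}
Choose $\alpha$ with $\alpha^{6}|E_{\alpha}|\gtrsim1$. Since $\alpha^{2}|E_{\alpha}|\lesssim|I|$, we have $\alpha^{4}|I|\gtrsim1$.

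Set $w_{n}=\psi(D/\delta-n)w$ and $b=\sup_{n}\|w_{n}\|_{L^{\infty}}$, and split $w^{2}=\sum w_{n}w_{n'}$ in two parts. The part with $|n-n'|\ge3$ is a bounded bilinear multiplier supported in $|\xi-\eta|\ge\delta$, so it is $O(\delta^{-1/2})$ in $L^{2}$, as in \eqref{eq:bil}. By \eqref{eq:orth}, the other part has $L^{4}$ norm at most $C(\sum\|w_{n}\|_{L^{8}}^{8/3})^{3/4}\lesssim b^{1/2}$, because $\|w_{n}\|_{L^{8}}^{8}\le b^{2}\|w_{n}\|_{L^{6}}^{6}\lesssim b^{2}\|w_{n}\|_{X}^{6}$. Thus $\alpha^{-6}\lesssim|E_{\alpha}|\lesssim\alpha^{-4}\delta^{-1}+\alpha^{-8}b^{2}$. Taking $\delta=C\alpha^{2}$ with $C$ large we get $b\gtrsim\delta^{1/2}$.
\end{proof}

\begin{lemma}\label{lem:comp}
Let convex symbols $\omega^{k}$ converge in $C^{1}_{loc}$ to $c\xi^{2}$, $c>0$, and let $I$ be compact. Assume that $w_{k}$ is bounded in $L^{\infty}(I;L^{2})$ and $(i\partial_{t}-\omega^{k}(D))w_{k}$ is bounded in $L^{1}(I;L^{2})\cap L^{6/5}(I\times\R)$. Then a subsequence converges in $L^{2}_{loc}(I\times\R)$, and weakly in $L^{2}(\R)$ at every time.
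\end{lemma}

\begin{proof}
For fixed $K$ the functions $\chi(D/K)w_{k}$ are bounded and equicontinuous. By \eqref{eq:bil} and convexity, the remainder is $O(K^{-1/2})$ in $L^{\infty}_{x}L^{2}_{t}$ for large $k$.
\end{proof}

On the cross section we use three known estimates. The first is the spectral cluster bound of Sogge \cite{So} and Smith and Sogge \cite{SS},
\begin{equation}\label{eq:cluster}
  \|\one{[\lambda,\lambda+1]}(\Lambda)g\|_{L^{r}(Y)}\lesssim(1+\lambda)^{\frac12-\frac2r}\|g\|_{L^{2}(Y)},\qquad 8\le r\le\infty.
\end{equation}
It implies Bernstein's inequality $\|g\|_{L^{s}}\lesssim\lambda^{1-2/s}\|g\|_{L^{2}}$, $s\ge2$, for $g$ with spectrum in $[0,\lambda]$. The second is the case $n=2$, $(p,q)=(15/2,10)$ of \cite[Theorem 1.1]{BSS}, classical for closed surfaces:
\begin{equation}\label{eq:BSS}
  \|e^{-i\theta\Lambda}g\|_{L^{15/2}([0,1];L^{10}(Y))}\lesssim\|\Lambda^{2/3}g\|_{L^{2}(Y)}.
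\end{equation}
In both, the mass is harmless since $\Lambda-(-\Delta_{Y})^{1/2}$ is bounded. The third is a standard consequence of Gaussian heat kernel bounds (see \cite{Ou}): for $\beta\in C^{\infty}_{c}(0,\infty)$, the kernel of $\beta(\Lambda/\lambda)$ is $O(\lambda^{2}(1+\lambda d(y,y'))^{-10})$.

With $U=\DL u+iu_{t}$, equation \eqref{eq:NLW} on a wire becomes
\begin{equation*}
  iU_{t}=\DL U+u^{5},\qquad u=\Re\DL^{-1}U,\qquad E(u)=\tfrac12\|U\|^{2}+\tfrac16\|u\|_{L^{6}}^{6}.
\end{equation*}
We set $S(I)=L^{5}(I;L^{10}(\Omega))$. Let $1=\sum\Pi_{\lambda,a}$ be a smooth partition, even in $\xi$, where $\lambda\gtrsim1$ and $a\ge1$ are dyadic and $\Pi_{\lambda,a}$ is the product of a cutoff to $\Lambda\sim\lambda$ and a cutoff to $|\xi|\sim a\lambda$ (to $|\xi|\lesssim\lambda$ if $a=1$). We apply \eqref{eq:str1} to each mode with $b\sim a^{3}\lambda$, and then the inequalities of Minkowski and Bernstein. This gives
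\begin{equation}\label{eq:piece}
  \|\DL^{-1}\Pi_{\lambda,a}U\|_{L^{q}_{t}L^{r}_{x}L^{s}_{y}}\lesssim a^{\frac3q-1}\lambda^{\frac1q-\frac2s}\|\Pi_{\lambda,a}U\|_{X}.
\end{equation}
If $g_{\lambda}$ has spectrum in $\Lambda\sim\lambda$, Bernstein's inequality and real interpolation between $L^{2}$ and $L^{\infty}$ show that $\|\sum g_{\lambda}\|_{L^{10}(Y)}^{10}\lesssim\sum\lambda^{8}\|g_{\lambda}\|_{L^{2}(Y)}^{10}$. Hence, for sums over any set of values of $\lambda$,
\begin{equation}\label{eq:l5}
  \Big\|\sum_{\lambda}\DL^{-1}\Pi_{\lambda,a}U\Big\|_{S}\lesssim a^{-2/5}\Big(\sum_{\lambda}\|\Pi_{\lambda,a}U\|_{X}^{5}\Big)^{1/5}.
\end{equation}
Summing \eqref{eq:l5} and \eqref{eq:piece} we obtain the Strichartz estimates (compare \cite{HV})
\begin{equation}\label{eq:str}
  \|\DL^{-1}U\|_{S(I)}+\|\DL^{-1}U\|_{L^{6}(I\times\Omega)}\lesssim\|U\|_{X(I)}.
\end{equation}

By a \emph{solution} we mean one with $U\in C(I;L^{2})$ and $u\in S$ locally in time. Since $\|u^{5}\|_{L^{1}L^{2}}=\|u\|_{S}^{5}$, estimate \eqref{eq:str} has the usual consequences. Maximal solutions exist, are unique and conserve the energy. Small solutions have small $S$ norm. A maximal solution with finite $S$ norm in one time direction is global and scatters in that direction. Subdividing the time interval, one also obtains the following \emph{stability} property. Let $\widetilde u$ solve \eqref{eq:NLW} on $I\ni t_{0}$ with a right hand side $F$, and let $\|\widetilde u\|_{S(I)}\le B$. If
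\begin{equation*}
  \|\DL^{-1}e^{-i(t-t_{0})\DL}(U_{0}-\widetilde U(t_{0}))\|_{S(I)}+\|F\|_{L^{1}(I;L^{2})}\le\epsilon\le\epsilon(B),
\end{equation*}
then the solution with $U(t_{0})=U_{0}$ exists on $I$ and $\|u-\widetilde u\|_{S(I)}\le C(B)\epsilon$.

We call a compact interval \emph{elementary} for a solution if its $S$ norm there equals $1$. We now show that, up to Lorentz boosts, Examples \ref{exa:small} and \ref{exa:large} describe the only ways to concentrate.

\begin{proposition}\label{pro:conc}
For every $E$ there are $c>0$ and a compact set $\mathcal K\subset L^{2}(\R)$, closed under conjugation, with the following property. If $E(u)\le E$ and $I$ is elementary for $u$, there are $t_{0}\in I$ and $0<\tau\le|I|/c$ such that one of the following holds:
\begin{itemize}
\item[(A)] $\tau\le1$, and $\int|u(t_{0})|^{2}\ge c\tau^{2}$ over some ball of radius $\tau/c$;
\item[(B)] $\tau=\delta^{-2}\ge c$, and for some $j\le 1/c$, $|\xi_{0}|\le1/c$, $x_{0}\in\R$ and $\varphi\in\mathcal K$,
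\begin{equation*}
  \Big|\int U_{j}(t_{0},x)e^{-i\xi_{0}x}\delta^{1/2}\varphi(\delta(x-x_{0}))\,dx\Big|\ge c.
\end{equation*}
\end{itemize}
In either case we say that $u$ \emph{concentrates at $t_{0}$ on the scale $\tau$}.
\end{proposition}

\begin{proof}
We have $\|U\|_{X(I)}\lesssim1$. By \eqref{eq:l5}, the pieces with large $a$ or small $X$ norm have a small sum in $S$, and the number of the other pieces is bounded. Hence $\|\Pi u\|_{S(I)}\gtrsim1$ for some $\Pi=\Pi_{\lambda,a}$ with $a\lesssim1$. Let $\epsilon=\epsilon(E)$ be a small constant, chosen below.

Suppose $\lambda\ge1/\epsilon$. Bernstein's inequality gives $\|\Pi u(t)\|_{L^{10}}\lesssim\lambda^{1/5}$, so $\lambda|I|\gtrsim1$. From $\|\Pi u\|_{S}\le\|\Pi u\|_{L^{6}}^{3/5}\|\Pi u\|_{L^{4}L^{\infty}}^{2/5}$ and \eqref{eq:piece} we get $\|\Pi u\|_{L^{6}}\gtrsim\lambda^{-1/6}$. The velocity $v=D\DL^{-1}$ stays away from $\pm1$ on the range of $\Pi$. Divide $(-1,1)$ into intervals $J$ of length $\epsilon$, and put $U_{J}=\one{J}(v)\Pi U$ and $w_{J}=\DL^{-1}U_{J}$. We claim that
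\begin{equation}\label{eq:narrow}
  \|w_{J}\|_{L^{6}}\lesssim\epsilon^{1/9}\lambda^{-1/6}\|U_{J}\|_{X}.
\end{equation}
It suffices to consider a free wave. Split it in $O(1/\epsilon)$ parts according to the time frequency $\DL$, using intervals of length $\epsilon\lambda$. On each part $\Lambda=\DL\sqrt{1-v^{2}}$ lies in an interval of length $O(\epsilon\lambda)$. By \eqref{eq:cluster}, Bernstein's inequality improves there by a factor $\epsilon^{1/2}$ in $L^{8}$, hence by $\epsilon^{4/9}$ in $L^{6}$. Summing the parts by \eqref{eq:orth} costs $\epsilon^{-1/3}$, and \eqref{eq:narrow} follows.

If $J,J'$ are neither equal nor adjacent, \eqref{eq:bil} for each pair of modes and Bernstein's inequality give $\|w_{J}w_{J'}\|_{L^{2}}\lesssim\epsilon^{-1/2}\lambda^{-1}$. With $\sum'$ denoting the sum over such pairs, we have $|\Pi u|^{2}\le3\sum|w_{J}|^{2}+\sum'|w_{J}w_{J'}|$, and so
\begin{equation*}
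  |\Pi u|^{6}\lesssim\Big(\sum|w_{J}|^{2}\Big)^{3}+|\Pi u|^{2}\Big({\sum}'|w_{J}w_{J'}|\Big)^{2}.
\end{equation*}
Integrating, $\lambda^{-1}\lesssim\epsilon^{2/3}\lambda^{-1}+C_{\epsilon}\lambda^{-2}\|\Pi u\|_{L^{\infty}}^{2}$. We fix $\epsilon$ small and find a point where $|\Pi u(t_{0},z_{0})|\gtrsim\lambda^{1/2}$. Since $\|u(t_{0})\|_{L^{6}}\lesssim1$, the part of the kernel of $\Pi$ outside the ball $B(z_{0},R/\lambda)$ contributes at most half of this value when $R$ is large. The Cauchy-Schwarz inequality on the ball gives (A) with $\tau=1/\lambda$.

If $\lambda<1/\epsilon$, the number of modes is bounded, and Lemma \ref{lem:inv1} applies to one mode $b(D)U_{j}$ of $\DL^{-1}\Pi U$. Here $b\in C^{\infty}_{c}$ belongs to a finite list, which forces $\delta+|\xi_{0}|\lesssim1$. The functions $\psi(\zeta)b(\xi_{0}+\delta\zeta)$ then lie in a compact set, and we obtain (B).
\end{proof}

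\section{The resonant system}\label{sec:RS}

In Sections \ref{sec:RS}--\ref{sec:rig}, $|w|$ and $(\cdot,\cdot)$ denote the norm and product of $L^{2}(Y)$, and
\begin{equation*}
  [w]=|\Lambda^{-1/3}w|,\qquad \|W\|_{*}^{2}=\sum_{j}\lambda_{j}^{-2/3}\|W_{j}\|_{L^{\infty}(\R)}^{2},\qquad H=\frac{D^{2}}{2\Lambda},\qquad V=\frac{D}{\Lambda}.
\end{equation*}
We refer to the spectral values of $V$ as \emph{velocities}.

By \eqref{eq:BSS} and H\"older's inequality, the real multilinear map which defines $\NN$ has norm at most $C[w_{1}]\cdots[w_{5}]$. Thus the mean in \eqref{eq:RS}, which clearly exists for finitely many modes, always exists, and
\begin{equation}\label{eq:lip}
  |\NN(w)-\NN(\widetilde w)|\lesssim([w]+[\widetilde w])^{4}[w-\widetilde w].
\end{equation}
With respect to the real scalar product, $\NN=\Lambda\nabla G$, where
\begin{equation*}
  G(w)=\frac16\Av_{\theta}\int_{Y}\left(\Re\,e^{-i\theta\Lambda}\Lambda^{-1}w\right)^{6},\qquad |\Lambda^{-1}w|^{6}\lesssim G(w)\lesssim[w]^{6}.
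\end{equation*}
The function $G$ is invariant under $e^{i\theta\Lambda}$. Hence $\NN$ commutes with $e^{i\theta\Lambda}$, and
\begin{equation}\label{eq:gauge}
  \Im(\NN(w),w)=0.
\end{equation}
It follows that \eqref{eq:RS} conserves the mass $\|W\|^{2}$. It is invariant under translations and under the transformations
\begin{equation*}
  \overline{W}(-t,x),\qquad N^{1/2}W(N^{2}t,Nx),\qquad e^{i\Lambda(vx-v^{2}t/2)}W(t,x-vt).
\end{equation*}

For $w=w(x)$ we have $\Lambda^{-1}\partial_{x}\NN(w)=G''(w)\Lambda\, iVw$. The operator $G''(w)\Lambda$ is the real adjoint of $\NN'(w)=\Lambda G''(w)$, so its norm is $O([w]^{4})$. Conjugating by $e^{ivx\Lambda}$ we obtain, for every $v\in\R$,
\begin{equation}\label{eq:null}
  (V-v)\NN(w)=-i\NN'(w)^{*}\,i(V-v)w,\qquad |(V-v)\NN(w)|\lesssim[w]^{4}|(V-v)w|.
\end{equation}
By approximation with finitely many modes, this holds whenever $w,Vw\in L^{2}$ and $\|w\|_{*}<\infty$.

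For the system we put $\|W\|_{S(I)}=\|[W]\|_{L^{5}(I;L^{10})}$. Estimate \eqref{eq:str1} with $b=\lambda_{j}$ gives
\begin{equation*}
  \|W\|_{S}+\|[W]\|_{L^{6}_{t,x}}+\big\|\,\|W\|_{*}\big\|_{L^{4}_{t}}\lesssim\|W\|_{X}.
\end{equation*}
In view of \eqref{eq:lip}, the local theory and the stability property of Section \ref{sec:str} hold for \eqref{eq:RS}. Let $M_{c}>0$ be the supremum of the numbers $M$ such that the solutions of mass at most $M$ have uniformly bounded $S$ norm. \emph{We assume $M_{c}<\infty$ until we reach a contradiction in Section \ref{sec:rig}.}

Let $I$ be elementary for a solution $W$ of bounded mass. The modes with $\lambda_{j}>\lambda$ contribute $O(\lambda^{1/5-1/3})$ to the $S$ norm, so Lemma \ref{lem:inv1} applies to a mode $j\lesssim1$. We translate $(t_{0},x_{0})$ to the origin, remove the velocity $v=\xi_{0}/\lambda_{j}$ by a boost, and rescale $N=\delta$ to $1$. We call the result the solution \emph{normalized on $I$}. Notice that $N^{2}|I|\gtrsim1$, and that weak limits of the initial values of normalized solutions are never zero.

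\begin{lemma}\label{lem:PS}
Let $W_{k}$ be solutions on intervals $J_{k}\ni0$ with $\limsup\|W_{k}\|^{2}\le M_{c}$ and $\|W_{k}\|_{S(J_{k})}\to\infty$. If $W_{k}(0)\rightharpoonup\varphi\ne0$, then $W_{k}(0)\to\varphi$ in $L^{2}$.
\end{lemma}

\begin{proof}
Otherwise $\|\varphi\|^{2}<M_{c}$ and $\limsup\|W_{k}(0)-\varphi\|^{2}<M_{c}$. The solutions $\Phi$ and $R_{k}$ with data $\varphi$ and $W_{k}(0)-\varphi$ are then bounded in $X(\R)$. By Lemma \ref{lem:comp}, applied to each mode, a subsequence satisfies $[R_{k}-R]\to0$ in $L^{2}_{loc}$ for some $R$. The $L^{6}$ bound improves this to $L^{5}_{loc}$. Hence $R$ solves \eqref{eq:RS} with zero datum, and $R=0$. Approximating $[\Phi]$ by bounded functions of compact support, we see that $[\Phi][R_{k}]\to0$ in $L^{5/2}L^{5}$. So $\Phi+R_{k}$ solves \eqref{eq:RS} up to an error $O([\Phi][R_{k}]([\Phi]+[R_{k}])^{3})$, which tends to $0$ in $L^{1}L^{2}$. By stability $\|W_{k}\|_{S}$ is bounded, a contradiction.
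\end{proof}

\begin{proposition}\label{pro:min}
There is a solution $W$ on $[0,\infty)$, and this half line is a union of consecutive elementary intervals $I_{0},I_{1},\dots$, with the following properties. The parameters $N_{i},v_{i}$ of the normalization on $I_{i}$ satisfy
\begin{equation}\label{eq:param}
  |I_{i}|\sim N_{i}^{-2},\qquad N_{i+1}\sim N_{i}\lesssim1,\qquad|v_{i+1}-v_{i}|\lesssim N_{i}.
\end{equation}
The values of the normalized solutions $W^{i}$, at the times corresponding to $I_{i}$, lie in a fixed compact subset of $L^{2}\setminus\{0\}$. In particular
\begin{equation}\label{eq:eta}
  \eta(A):=\sup_{i}\sup_{t\in I_{i}}\|\one{|V-v_{i}|\ge AN_{i}}W(t)\|\to0\qquad\text{as }A\to\infty.
\end{equation}
\end{proposition}

\begin{proof}
Take solutions $W_{k}$ of mass at most $M_{c}+1/k$, defined on $2k+1$ consecutive elementary intervals. Normalize $W_{k}$ on the interval with the largest $N$. Reversing time if necessary, we may assume that at least $k$ intervals follow it. All intervals now have length $\gtrsim1$, so $\|W_{k}\|_{S(J)}^{5}\lesssim1+|J|$ for every subinterval $J$. By Lemma \ref{lem:PS}, a subsequence of $W_{k}(0)$ converges. By stability, the solution $W$ starting from the limit exists on $[0,\infty)$, has infinite $S$ norm, and satisfies
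\begin{equation}\label{eq:growth}
  \|W\|_{S(J)}^{5}\lesssim1+|J|.
\end{equation}

Divide $[0,\infty)$ into elementary intervals $I_{i}$. By Lemma \ref{lem:PS}, any sequence $i\to\infty$ has a subsequence along which $W^{i}(0)$ converges. By stability, the maximal solution $\widetilde W$ starting from the limit has infinite $S$ norm in both time directions. Choose a compact interval $J$ on which its norm exceeds $2$ on both sides of $0$. Then $W^{i}\to\widetilde W$ in $C(J;L^{2})\cap S(J)$. Hence the rescaled intervals $I_{i-1},I_{i},I_{i+1}$ are eventually contained in $J$, and their lengths are bounded below. This proves the compactness, and also $|I_{i}|\sim|I_{i+1}|\sim N_{i}^{-2}$. Now \eqref{eq:growth}, applied to a large fixed number of consecutive intervals, gives $N_{i}\lesssim1$. The bound on $v_{i+1}-v_{i}$ follows from \eqref{eq:eta} at the common endpoint of $I_{i}$ and $I_{i+1}$.
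\end{proof}

\section{Smoothing estimates}\label{sec:smoo}

The purpose of this section is to control the fast part of the solution of Proposition \ref{pro:min} over many elementary intervals. We use the measures
\begin{equation*}
  \kappa_{a}=\delta_{0}+\frac{a\,dx}{1+a^{2}x^{2}},\qquad\text{which satisfy}\qquad\kappa_{a}*\kappa_{a}\lesssim\kappa_{a}.
\end{equation*}
A \emph{multiplier of scale $L$} is a function of $V$ which acts on each mode $j$ by convolution with a measure dominated by $C\kappa_{\lambda_{j}L}$. An example is $b((V-v)/L)$, where $b$ is a constant plus a test function; if $b$ vanishes near $0$, it can also be replaced by $b(\zeta)/\zeta$. The symbols below range in bounded families, so that $C$ is uniform. Set
\begin{equation*}
  \rho_{L}(h)=\sum_{j}\kappa_{\lambda_{j}L}*|h_{j}|^{2}.
\end{equation*}
If $T$ has scale $L$, then $|Th|^{2}\le\rho_{L}(Th)\lesssim\rho_{L}(h)$ and $\|Th\|_{*}\lesssim\|h\|_{*}$.

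We first prove a linear estimate with a moving weight. The pairing of two conservation laws with different velocities is in the spirit of \cite{PV,IT}.

\begin{lemma}\label{lem:smoo}
Let $J$ be a compact interval, $L>0$, $v\in\R$, and let $\epsilon$ be small. Assume $0\le\QQ\le g(t,x)+\beta(t)$ on $J\times\R$, where $g,\beta\ge0$, $g_{t}+p_{x}$ is a measure $s$, and
\begin{equation*}
  |p-vg|\le\epsilon Lg,\qquad\sup_{J}\int g\,dx+|s|(J\times\R)\le\epsilon L,\qquad\int_{J}\beta\le\epsilon.
\end{equation*}
Let $h\in X(J)$ have velocities in $|V-v|\ge L/8$ and solve $(i\partial_{t}-H)h=T_{1}F_{1}+T_{2}F_{2}$, where $T_{1}(t),T_{2}(t)$ have scale $L$. Then
\begin{equation*}
  \sup_{J}\|h\|^{2}+\Big(\int_{J}\|h\|_{*}^{4}\Big)^{\frac12}+\iint\QQ\rho_{L}(h)\lesssim\inf_{J}\|h\|^{2}+\epsilon\iint\frac{|F_{1}|^{2}+|F_{2}|^{2}}{\QQ}.
\end{equation*}
\end{lemma}

\begin{proof}
By symmetry we take $L=1$, $v=0$. Fix $t_{0}\in J$ and a mode $j$. Write $\lambda=\lambda_{j}$, and let $h,F$ now denote the $j$th components of the solution and of the right hand side. Put
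\begin{equation*}
  q=\kappa_{\lambda}*(g+\beta),\qquad \mathsf{h}=\sup_{J}\|h\|,\qquad \mathsf{f}^{2}=\iint q^{-1}|F|^{2}.
\end{equation*}
The Cauchy-Schwarz inequality gives $\mathsf{f}^{2}\lesssim\iint\QQ^{-1}(|F_{1,j}|^{2}+|F_{2,j}|^{2})$, and clearly $\iint\QQ\,\kappa_{\lambda}*|h|^{2}\le\iint q|h|^{2}$. Since we can sum over $j$, it is enough to bound $\mathsf{h}^{2}$, $\iint q|h|^{2}$ and $\lambda^{-1/2}\|h\|_{L^{4}L^{\infty}}^{2}$ by $C(\|h(t_{0})\|^{2}+\epsilon\mathsf{f}^{2})$.

Let $\sigma$ be a small absolute constant. Write $h=\sum h_{n}$, $h_{n}=P_{n}h$, where $P_{n}$ is a smooth cutoff to $|V-c_{n}|\le\sigma|c_{n}|$, and the $c_{n}$ run through two geometric sequences of opposite signs, with $|c_{n}|\ge1/16$. With $a=\sigma|c_{n}|\lambda$, let $g_{n},p_{n}$ be the convolutions of $g,p$ with $\kappa_{a}*\kappa_{\lambda}$. We multiply the identity
\begin{equation*}
  \partial_{t}|h_{n}|^{2}+\partial_{x}\Re(\overline{h_{n}}Vh_{n})=2\Im(\overline{h_{n}}P_{n}F)
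\end{equation*}
by $\int_{-\infty}^{x}g_{n}=O(\epsilon)$ and integrate by parts, obtaining
\begin{equation*}
  \Big|\iint g_{n}\Re(\overline{h_{n}}Vh_{n})-p_{n}|h_{n}|^{2}\Big|\lesssim\epsilon\mathsf{h}^{2}+\epsilon\mathsf{f}\Big(\iint(\kappa_{a}*q)|h_{n}|^{2}\Big)^{1/2}.
\end{equation*}
Let $A_{n}=\iint g_{n}|h_{n}|^{2}$, which is finite since $h_{n}$ is bounded. The last integral is at most $A_{n}+C\epsilon\mathsf{h}^{2}$. Since $\kappa_{a}*g_{n}\lesssim g_{n}$, we have $\iint g_{n}|(V-c_{n})h_{n}|^{2}\lesssim\sigma^{2}c_{n}^{2}A_{n}$. Moreover $|p_{n}|\le\epsilon g_{n}$, so the left hand side is at least $|c_{n}|A_{n}/2$. Thus $|c_{n}|A_{n}\lesssim\epsilon\mathsf{h}^{2}+\epsilon^{2}\mathsf{f}^{2}$. Summing the square roots, using $g_{n}\ge\kappa_{\lambda}*g$, and adding the contribution of $\beta$, we get
\begin{equation}\label{eq:kato}
  \iint q|h|^{2}\lesssim\epsilon\mathsf{h}^{2}+\epsilon^{2}\mathsf{f}^{2}.
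\end{equation}
Together with $\mathsf{h}^{2}\le\|h(t_{0})\|^{2}+2\mathsf{f}(\iint q|h|^{2})^{1/2}$, this gives the first two bounds. The dual of \eqref{eq:kato} for free solutions is $\|\int_{J}e^{itH}\one{|V|\ge1/8}F\,dt\|\lesssim\epsilon^{1/2}\mathsf{f}$. We combine it with \eqref{eq:str1}. Since $2<4$, the lemma of Christ and Kiselev \cite{CK01} allows us to pass to the retarded integral, which gives the third bound.
\end{proof}

Let $W$ be the solution of Proposition \ref{pro:min}, and let $A$ be a large constant. For $t\in I_{i}$, set $v(t)=v_{i}$ and let $L_{0}(t)$ be the least dyadic number $\ge AN_{i}$. Fix a dyadic $K\ge2\sup L_{0}$. With $P_{L}=\chi((V-v(t))/L)$, we decompose $W=\sum W_{L}$ over dyadic $L$, where
\begin{equation*}
  W_{L_{0}}=P_{L_{0}}W,\qquad W_{L}=(P_{L}-P_{L/2})W\quad(L_{0}<L<K),\qquad W_{K}=(1-P_{K/2})W,
\end{equation*}
and $W_{L}=0$ otherwise. We write $\rho_{L}=\rho_{L}(W_{L})$ and
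\begin{equation*}
  \QQ=\Big(\sum_{L<K}[W_{L}]+\|W_{K}\|_{*}\Big)^{4},\qquad e_{L}(t)=\int\QQ\rho_{L}\,dx+\|W_{L}\|_{*}^{4},
\end{equation*}
\begin{equation*}
  f_{L}(t)=\sum_{L'}\min(1,L'/L)\,e_{L'}^{1/2},\qquad d\mu=\Big(\frac{AN_{i}}{|I_{i}|}+\sum_{L}Le_{L}\Big)dt\quad\text{on }I_{i}.
\end{equation*}
The measure $\mu$ is locally finite, and by Schur's test
\begin{equation}\label{eq:schur}
  \sum_{L}Lf_{L}^{2}\,dt\lesssim d\mu.
\end{equation}

\begin{theorem}\label{the:long}
If $A$ is large enough, the following holds uniformly in $K$ and in $I=I_{0}\cup\dots\cup I_{n}$. First,
\begin{equation}\label{eq:long}
  \mu(I)\lesssim A\sum_{i\le n}N_{i}+\inf_{t\in I}\big\|\min(|V-v(t)|,K)^{1/2}W(t)\big\|^{2}.
\end{equation}
Second, if $C\mu(I)\le L\le K$, the quantity $y_{L}=(\sup_{I}\|W_{L}\|^{2}+\int_{I}e_{L})^{1/2}$ satisfies
\begin{equation}\label{eq:yL}
  y_{L}\lesssim\inf_{t\in I}\|\one{|V-v(t)|\ge L/16}W(t)\|+(\mu(I)/L)^{1/4}\|f_{L}\|_{L^{2}(I)}.
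\end{equation}
\end{theorem}

\begin{proof}
The implicit constants in this proof do not depend on $A$, nor on the small parameter $\theta$ introduced below.

\emph{Step 1: the nonlinear term.} Let $T$ be a smooth cutoff of scale $L\le K$ which vanishes on $|V-v(t)|\le L/16$, and put $W_{<L}=\sum_{L'<L}W_{L'}$. Then
\begin{equation}\label{eq:force}
  T\NN(W)=TF_{1}+\frac{LT}{V-v}F_{2},\quad F_{1}=\NN(W)-\NN(W_{<L}),\quad F_{2}=\frac{V-v}{L}\NN(W_{<L}),
\end{equation}
and both multipliers have scale $L$. If $L=L_{0}$ then $F_{2}=0$ and $T$ need not vanish anywhere. For $L'<K$ we have $|(V-v)W_{L'}|\lesssim L'\rho_{L'}^{1/2}$. Thus \eqref{eq:lip} and \eqref{eq:null} give $|F_{1}|+|F_{2}|\lesssim\QQ\sum\min(1,L'/L)\rho_{L'}^{1/2}$, and
\begin{equation}\label{eq:force2}
  \int\QQ^{-1}(|F_{1}|^{2}+|F_{2}|^{2})\,dx\lesssim f_{L}^{2}.
\end{equation}

\emph{Step 2: the weight.} Call an interval $J\subseteq I$ a \emph{window} for $L\le K$ if $L_{0}<L$ on $J$, $\mu(J)\le\theta^{2}L$, and $v(t)$ varies by at most $\theta L$ on $J$. Let $v_{J}$ be one of its values. We claim that on a window $\QQ$ satisfies the assumptions of Lemma \ref{lem:smoo}, with $v=v_{J}$, $\epsilon=C\theta$, and constant multiples of
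\begin{equation*}
  g=\sum_{L'\le\theta L}L'\rho_{L'},\qquad\beta=\Big(\sum_{L'>\theta L}\|W_{L'}\|_{*}\Big)^{4}.
\end{equation*}
H\"older's inequality gives $\int_{J}\beta\lesssim\mu(J)/(\theta L)\le\theta$, and clearly $\int g\,dx\lesssim\theta L$. For $L'\le\theta L$ we have $|W_{L'}|^{2}\le g/L'$, and $|\Lambda^{-1/2}W_{L'}|^{2}\lesssim L'$ by Bernstein's inequality on each mode. As $[w]\le|w|^{1/3}|\Lambda^{-1/2}w|^{2/3}$, we get
\begin{equation*}
  [W_{L'}]\lesssim\min\big((g/L')^{1/2},(gL')^{1/6}\big).
\end{equation*}
The sum over $L'$ is $O(g^{1/4})$, so $\QQ\lesssim g+\beta$.

Inside each $I_{i}$, the mass identities for the modes of $W_{L'}$ give $\partial_{t}\rho_{L'}+\partial_{x}p_{L'}=s_{L'}$ with $|p_{L'}-v_{i}\rho_{L'}|\lesssim L'\rho_{L'}$. By Step 1 at the scale $L'$,
\begin{equation*}
  \int|s_{L'}|\,dx\lesssim\int(|F_{1}|+|F_{2}|)\rho_{L'}^{1/2}dx\lesssim f_{L'}e_{L'}^{1/2}.
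\end{equation*}
Thus the flux of $g$ is as required, and by \eqref{eq:schur} these sources contribute $O(\mu(J))$ to $|s|$. It remains to count the jump of $g$ between $I_{i}$ and $I_{i+1}$, which vanishes unless $AN_{i}\lesssim\theta L$. The terms with $L'\lesssim AN_{i}$ contribute $O(AN_{i})$ to its $L^{1}$ norm. For larger $L'$, by \eqref{eq:param} the symbol defining $W_{L'}$ changes by $O(N_{i}/L')$ and is supported in $|V-v_{i}|\sim L'$. By orthogonality these terms contribute $O(N_{i})$ in total. So all the jumps in $J$ add up to $O(\mu(J)+\theta L)$, and the claim is proved.

\emph{Step 3: the estimate on a window.} Let $b(\zeta)$ be smooth, equal to $1$ for $1/4\le|\zeta|\le4$ and supported in $1/8\le|\zeta|\le8$. Let $d_{L}(t)$ be the norm of the part of $W(t)$ with $L/16\le|V-v(t)|\le16L$. When $L=K$, we drop the upper bounds in these definitions. We apply Lemma \ref{lem:smoo} to $h=b((V-v_{J})/L)W$, using Step 1. The function $W_{L}$ is obtained from $h$ by a multiplier of scale $L$. The right hand side in the lemma is $O(1)$ by \eqref{eq:schur}, so it also controls $\int_{J}\|h\|_{*}^{4}$. Therefore
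\begin{equation}\label{eq:window}
  \sup_{J}\|W_{L}\|^{2}+\int_{J}e_{L}\lesssim\inf_{J}d_{L}^{2}+\theta\int_{J}f_{L}^{2}.
\end{equation}
If $L\ge C\mu(I)$, then $I$ is itself a window with $\theta=(\mu(I)/L)^{1/2}$. This proves \eqref{eq:yL}.

\emph{Step 4: summation.} Fix $L\le K$. A component of $\{t\in I:L_{0}(t)<L\}$ different from $I$ is adjacent to an interval where $L_{0}\ge L$. By \eqref{eq:param} it has $\mu$-measure $\gtrsim L$. Hence, for small $\theta$, we can cut all components into intervals $J$ with $\theta^{2}L/2\le\mu(J)\le\theta^{2}L$. The only exception occurs when the component is $I$ and $\mu(I)<\theta^{2}L/2$; then we take $J=I$. On each $J$ the velocity $v$ varies by $O(L/A)$, so $J$ is a window if $A$ is large in terms of $\theta$. Apart from the exceptional case, $L\inf_{J}d_{L}^{2}\le2\theta^{-2}\int_{J}d_{L}^{2}\,d\mu$. Moreover $\sum_{L>L_{0}(t)}d_{L}(t)^{2}\lesssim\eta(A/16)^{2}$. We multiply \eqref{eq:window} by $L$ and sum over $J$ and $L$. For any $t_{0}\in I$ we obtain
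\begin{equation*}
  \int_{I}\sum_{L>L_{0}}Le_{L}\,dt\lesssim\big(\theta^{-2}\eta(A/16)^{2}+\theta\big)\mu(I)+\sum_{L\le K}Ld_{L}(t_{0})^{2}.
\end{equation*}
For the lowest piece, H\"older's inequality gives
\begin{equation*}
  L_{0}e_{L_{0}}\lesssim L_{0}\Big(\sum_{L}\|W_{L}\|_{*}\Big)^{4}\lesssim L_{0}\|W\|_{*}^{4}+\sum_{L>L_{0}}Le_{L},
\end{equation*}
and $\int_{I_{i}}\|W\|_{*}^{4}\lesssim1$. Choosing first $\theta$ small and then $A$ large, we absorb $\mu(I)$ and obtain \eqref{eq:long}.
\end{proof}

\section{Scattering for the resonant system}\label{sec:rig}

We fix $A$ and show that the solution of Proposition \ref{pro:min} cannot exist. There are two cases.

\subsection*{The case $\sum N_{i}<\infty$}
After a boost we may assume $v_{i}\to0$. Let $n\to\infty$ in Theorem \ref{the:long}, with $K$ fixed. Since $N_{i}\to0$, both infima tend to $0$ by \eqref{eq:eta}. So on $I=[0,\infty)$ we have, uniformly in $K$,
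\begin{equation*}
  \mu(I)\lesssim1,\qquad y_{L}\lesssim L^{-1/4}\|f_{L}\|_{L^{2}}\quad\text{for }C\le L\le K.
\end{equation*}
By \eqref{eq:schur}, $\|f_{L}\|_{L^{2}}\lesssim L^{-1/2}$, whence $y_{L}\lesssim L^{-3/4}$. We insert this bound in
\begin{equation*}
  \|f_{L}\|_{L^{2}}\lesssim L^{-1}+\sum_{C\le L'\le K}\min(1,L'/L)y_{L'}
\end{equation*}
and get $y_{L}\lesssim L^{-1}$. A second insertion gives $y_{L}\lesssim L^{-9/8}$. Taking $L=K$, we find that $\sup_{t}\|\one{|V|\ge2K}W(t)\|\lesssim K^{-9/8}$ for large $K$. Together with \eqref{eq:eta}, this shows that $VW$ is continuous in $L^{2}$ and $\|VW(t)\|\to0$. The Gagliardo-Nirenberg inequality on each mode gives $\|[W]\|_{L^{6}}\lesssim\|W\|^{2/3}\|VW\|^{1/3}$. Hence
\begin{equation*}
  \mathcal E(W(t))=\int\frac14|VW|^{2}+G(W)\,dx\to0\qquad\text{as }t\to\infty.
\end{equation*}

On the other hand $\mathcal E$ is conserved. Indeed, on compact time intervals $VW\in X$ by \eqref{eq:null}. By \eqref{eq:str1} with $q=10$ and Sobolev embedding, $\|W_{j}\|_{L^{10}_{t,x}}\lesssim\lambda_{j}^{3/10}(\|W_{j}\|_{X}+\|VW_{j}\|_{X})$. Let $P$ be the projection on $j\le k$, $|\xi|\le k$, and $w=PW$. As $k\to\infty$, we have $w\to W$ and $Vw\to VW$ in $X$. Thus $\NN(w)\to\NN(W)$ in $L^{2}_{t,x}$ and, by \eqref{eq:null}, $V\NN(w)\to V\NN(W)$ in $L^{1}L^{2}$. Therefore
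\begin{equation*}
  \frac{d}{dt}\mathcal E(w)=\frac12\Im\langle V(\NN(W)-\NN(w)),Vw\rangle+\Im\langle P\NN(W),\Lambda^{-1}\NN(w)\rangle\to0\quad\text{in }L^{1}_{t}.
\end{equation*}
It follows that $\mathcal E(W)=0$, so $W=0$, a contradiction.

\subsection*{The case $\sum N_{i}=\infty$}
Let $I=I_{0}\cup\dots\cup I_{n}$ and $\Sigma=\sum_{i\le n}N_{i}$. We shall choose large constants $R$, $\nu$, $B$ in this order, and then let $n\to\infty$. Take $K\sim B\Sigma$, so that $|v(t)|\le K/2$ on $I$. Since $N_{i}\lesssim1$ and $K\to\infty$, \eqref{eq:eta} shows that the infimum in \eqref{eq:long} is $o(K)$, and the one in \eqref{eq:yL} with $L=K$ is $o(1)$. So for large $n$ we have $\mu(I)\lesssim\Sigma$ and $\|f_{K}\|_{L^{2}}\lesssim B^{-1/2}$, and then $y_{K}\lesssim B^{-3/4}$. Thus
\begin{equation}\label{eq:small}
  K\int_{I}e_{K}^{1/2}f_{K}\,dt\lesssim B^{-1/4}\Sigma.
\end{equation}

We next construct a slowly varying scale. Among the blocks of $\nu$ consecutive indices in $\{0,\dots,n\}$ which contain $i$, take one where the minimum of $N$ is largest, and call this minimum $\widetilde N_{i}$. Then
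\begin{equation}\label{eq:tilde}
  c(\nu)N_{i}\le\widetilde N_{i}\le N_{i},\qquad\sum_{i<n}|\widetilde N_{i+1}-\widetilde N_{i}|\le\frac2\nu\sum_{i\le n}\widetilde N_{i}.
\end{equation}
The second bound holds because each set $\{i:\widetilde N_{i}>\alpha\}$ is a union of blocks. If $\widetilde N_{i+1}>\widetilde N_{i}$, the block chosen for $i+1$ starts at $i+1$, and shifting it by one step shows that $\widetilde N_{i}=N_{i}$. By symmetry, $\widetilde N_{i}\ne\widetilde N_{i+1}$ implies $\widetilde N_{i}\sim\widetilde N_{i+1}\sim N_{i}$. Put $\widetilde N_{n+1}=\widetilde N_{n}$, and define $\ell(t)$ by letting $R/\ell$ go linearly from $\widetilde N_{i}$ to $\widetilde N_{i+1}$ on $I_{i}$. For large $R$ we have $1/\ell\le N_{i}$ on $I_{i}$, and
\begin{equation}\label{eq:ell}
  \int_{I_{i}}\ell^{-3}dt\lesssim R^{-3}\widetilde N_{i},\qquad\int_{I_{i}}\dot\ell^{2}\ell^{-1}dt\lesssim R|\widetilde N_{i+1}-\widetilde N_{i}|.
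\end{equation}

Let $P=\chi(V/4K)$ and $w=PW=W_{<K}+PW_{K}$. This function solves \eqref{eq:RS} with the error $\mathcal R=P\NN(W)-\NN(w)$. Up to terms containing $\mathcal R$, the densities $\rho=|w|^{2}$ and $p=\Re(Vw,w)$ satisfy
\begin{equation*}
  \rho_{t}+p_{x}=0,\qquad p_{t}+\sigma_{x}=0,\qquad\sigma=|Vw|^{2}-\tfrac14\partial_{x}^{2}|\Lambda^{-1}w|^{2}+4G(w).
\end{equation*}
Let $a$ be odd, with $a'$ a strictly positive Schwartz function whose Fourier transform has compact support. With $z=(x-x')/\ell$, consider
\begin{equation*}
  \mathcal I(t)=\iint a(z)p(x)\rho(x')\,dxdx'.
\end{equation*}
As $a$ is odd, $p$ can be replaced here by $p-v\rho$. Hence $|\mathcal I|\lesssim\|(V-v)w\|=o(K)$. We have
\begin{equation}\label{eq:mor}
  \dot{\mathcal I}=\frac1\ell\iint a'(z)\Big(\sigma(x)\rho(x')-p(x)p(x')-\dot\ell z\,p(x)\rho(x')\Big)+\Im\langle\mathcal R,(Z+2a_{0})w\rangle,
\end{equation}
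where $Z=a_{1}(V-v)+(V-v)a_{1}$, $a_{1}=a(\cdot/\ell)*\rho$ and $a_{0}=-a(\cdot/\ell)*(p-v\rho)$.

We claim that the last term is $O(Ke_{K}^{1/2}f_{K})$. We have $|a_{1}|\lesssim1$, $|\partial_{x}a_{1}|\lesssim L_{0}$ and $|a_{0}|\lesssim K$. Multiplication by $a_{0}$ or $a_{1}$ changes velocities by $O(1)$. It follows that $|Zw|\lesssim\sum L\rho_{L}^{1/2}$, $|ZPW_{K}|\lesssim K\rho_{K}^{1/2}$ and $(1-P)ZW_{<K}=0$. Thus
\begin{equation*}
  \langle\mathcal R,Zw\rangle=\langle\NN(W)-\NN(w),Zw\rangle-\langle(1-P)\NN(W),ZPW_{K}\rangle.
\end{equation*}
The first term obeys the claim because $|\NN(W)-\NN(w)|\lesssim\QQ\rho_{K}^{1/2}$. The second does by \eqref{eq:force} and \eqref{eq:force2} with $L=K$, after moving the multipliers to the second factor. By \eqref{eq:gauge},
\begin{equation*}
  \Im\langle\mathcal R,a_{0}w\rangle=-\Im\langle(1-\chi(V/K))\NN(W),a_{0}(1-P)W_{K}\rangle-\Im\langle(1-P)\NN(W),a_{0}PW_{K}\rangle,
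\end{equation*}
and both terms are estimated in the same way. This proves the claim.

In the integral in \eqref{eq:mor}, set $b=p/\rho$ and use $|Vw|^{2}\ge\rho b^{2}$. After symmetrization in $x,x'$, the terms containing $|Vw|^{2}$ or $p$ are bounded below by
\begin{equation*}
  \frac1{2\ell}\iint a'(z)\rho(x)\rho(x')\Big((b(x)-b(x'))^{2}-\dot\ell z(b(x)-b(x'))\Big)\ge-C\dot\ell^{2}\ell^{-1}.
\end{equation*}
The term with $\partial_{x}^{2}$ is $O(\ell^{-3})$, by two integrations by parts. For the term with $G$, let $a_{*}(x)=\inf_{|z|\le|x|}a'(z)$. The functional $\iint a_{*}(x-x')G(\varphi(x))|\varphi(x')|^{2}$ is positive and lower semicontinuous on $L^{2}\setminus\{0\}$. Hence it is bounded below near the compact set of Proposition \ref{pro:min}. Since $\sup_{t}\|w-W\|\to0$ and $1/\ell\le N_{i}$, the term with $G$ is at least $cN_{i}^{2}/\ell$ on $I_{i}$.

We integrate \eqref{eq:mor} over $I$ and use \eqref{eq:small}, \eqref{eq:tilde} and \eqref{eq:ell}:
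\begin{equation*}
  \Big(\frac cR-\frac C{R^{3}}-\frac{CR}\nu\Big)\sum_{i\le n}\widetilde N_{i}\le CB^{-1/4}\Sigma+o(\Sigma).
\end{equation*}
For large $R$ and then large $\nu$, the left hand side is at least $c(R,\nu)\Sigma$. For large $B$ this is a contradiction.

\medskip

Both cases being impossible, $M_{c}=\infty$. We record the result.

\begin{theorem}\label{the:RS}
For every $W_{0}\in L^{2}(\R\times Y)$, the solution of \eqref{eq:RS} with $W(0)=W_{0}$ is global and satisfies $\|W\|_{S(\R)}\le C(\|W_{0}\|)$. Moreover $e^{itH}W(t)$ converges in $L^{2}$ as $t\to\pm\infty$.
\end{theorem}

\section{Scattering on wires}\label{sec:wire}

\begin{theorem}\label{the:wire}
Let $Y$ be a compact connected Riemannian surface with smooth, possibly empty, boundary. Let $m\ge0$, with $m>0$ if $\partial Y=\emptyset$, and let $\Omega=\R\times Y$. For all real data in $H^{1}_{0}(\Omega)\times L^{2}(\Omega)$, the solution of \eqref{eq:NLW} is global and satisfies \eqref{eq:main}. There are Dirichlet solutions $u^{\pm}$ of the linear equation such that
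\begin{equation}\label{eq:scat}
  \|u(t)-u^{\pm}(t)\|_{H^{1}}+\|u_{t}(t)-u^{\pm}_{t}(t)\|_{L^{2}}\to0\qquad\text{as }t\to\pm\infty.
\end{equation}
\end{theorem}

Let $E_{c}>0$ be the supremum of the numbers $E$ such that the solutions of energy at most $E$ have uniformly bounded $S$ norm. It is enough to prove $E_{c}=\infty$, so we assume $E_{c}<\infty$. We need three preliminary results. The first is an estimate of Morawetz type, close to the one in \cite{N1}.

\begin{lemma}\label{lem:mean}
Every solution on $[0,\infty)$ satisfies $T^{-1}\int_{0}^{T}\int_{\Omega}u^{6}\to0$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Let $e(t,x)$ be the integral over $Y$ of the energy density, $p=-\int_{Y}u_{t}u_{x}$, and $\sigma=\int_{Y}(u_{t}^{2}+u_{x}^{2})-e$. Then $e_{t}+p_{x}=p_{t}+\sigma_{x}=0$; this follows by regularization, since $u^{5}\in L^{1}_{loc}L^{2}$. Given $\epsilon>0$, let $h''\in C^{\infty}_{c}(-1,1)$ be nonnegative and equal to $1$ on $[-1+\epsilon,1-\epsilon]$. With $z=x/t$ and $\varphi=th(z)$, a computation gives
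\begin{equation*}
  \frac d{dt}\int\varphi_{t}e+\varphi_{x}p=\int_{\Omega}\frac{h''(z)}t\Big((u_{x}+zu_{t})^{2}+\frac{1-z^{2}}3u^{6}+\frac{1-z^{2}}4(\partial_{t}^{2}-\partial_{x}^{2})u^{2}\Big).
\end{equation*}
The integral on the left is bounded, and so is $\|u(t)\|$. Integrating the last term by parts, we obtain $\int_{1}^{\infty}t^{-1}\int_{|x|\le(1-\epsilon)t}u^{6}<\infty$. So this region contributes $o(1)$ to the mean. Next, $e-|p|\ge\frac16\int_{Y}u^{6}$. By the first conservation law, the region $|x|\ge t+R$ contributes at most $\epsilon$ for large $R$, and the integral of $\int_{Y}u^{6}$ along almost every line $\pm x=t+c$ is at most $6E(u)$. The remaining region is covered, for $t\le T$, by such lines with $-\epsilon T\le c\le R$. It therefore contributes $O(\epsilon+R/T)$.
\end{proof}

\begin{lemma}\label{lem:remove}
For every $c>0$ there are $\epsilon,C>0$ with the following property. Let $u$ be a solution on $[t_{0},t_{1}]$ with $E(u)\le E_{c}+\epsilon$. Let $\Phi=e^{-it\DL}g$ be a free wave with $\|g\|\le1$ and
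\begin{equation*}
  |\langle U(t_{0}),\Phi(t_{0})\rangle|\ge c,\qquad\|\DL^{-1}\Phi\|_{S([t_{0},\infty))}+\|\DL^{-1}\Phi(t_{0})\|_{L^{6}}\le\epsilon.
\end{equation*}
Then $\|u\|_{S([t_{0},t_{1}])}\le C$.
\end{lemma}

\begin{proof}
At time $t_{0}$, the datum $U-\langle U,\Phi\rangle\Phi$ has energy at most $E_{c}-c^{2}/2+O(\epsilon)\le E_{c}-c^{2}/4$. The corresponding solution has $S$ norm bounded in terms of $c$, and we apply stability.
\end{proof}

\begin{proposition}\label{pro:limit}
Let $u_{k}$ be solutions on $[0,b_{k}]$ with $\limsup E(u_{k})\le E_{c}$ and $\|u_{k}\|_{S([0,b_{k}])}\to\infty$. Assume that $u_{k}$ concentrates at time $0$ on the scale $\tau_{k}$, and that
\begin{equation}\label{eq:stable}
  \sup_{k}\|u_{k}\|_{S([0,\min(T\tau_{k},b_{k})])}<\infty\qquad\text{for every }T.
\end{equation}
Then $\tau_{k}$ is bounded away from $0$ and $\infty$. After translations in $x$, a subsequence converges weakly to a solution $u_{\infty}$ on $[0,\infty)$ with $E(u_{\infty})\le E_{c}$ and infinite $S$ norm.
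\end{proposition}

\begin{proof}
We pass to subsequences freely. For every $T$, the norm of $u_{k}$ on $[T\tau_{k},b_{k}]$ tends to infinity. By Lemma \ref{lem:remove}, there is no bounded sequence of free waves $\Phi_{k}$ such that
\begin{equation}\label{eq:pair}
  \liminf_{T\to\infty}\liminf_{k\to\infty}|\langle U_{k}(T\tau_{k}),\Phi_{k}(T\tau_{k})\rangle|>0,
\end{equation}
\begin{equation}\label{eq:ext}
  \lim_{T\to\infty}\limsup_{k\to\infty}\Big(\|\DL^{-1}\Phi_{k}\|_{S([T\tau_{k},\infty))}+\|\DL^{-1}\Phi_{k}(T\tau_{k})\|_{L^{6}}\Big)=0.
\end{equation}
We shall construct such a sequence whenever the conclusion fails.

\emph{The case $\tau_{k}\to0$.} Here (A) holds. Take local coordinates near the ball in (A), and use boundary normal coordinates if its distance from $\partial\Omega$ is $O(\tau_{k})$. After a dilation by $1/\tau_{k}$ and an affine change of variables, the metrics converge locally smoothly to the Euclidean metric on $\Omega_{\infty}$, which is $\R^{3}$ or a half space. The functions $\tau_{k}^{1/2}u_{k}(\tau_{k}\,\cdot)$ have bounded energy and, by \eqref{eq:stable}, are bounded in $L^{5}([0,T];L^{10})$. They converge at every time, locally weakly in the energy space, to a Dirichlet solution $\widetilde u\in L^{5}_{loc}L^{10}$ of $\widetilde u_{tt}-\Delta\widetilde u+\widetilde u^{5}=0$ on $\Omega_{\infty}$. By (A) and Rellich's theorem, $\widetilde u\ne0$. On $\R^{3}$, every finite energy solution in this class is asymptotic, in $\dot H^{1}\times L^{2}$, to a free wave of the same energy \cite{ShS,BS,BG}. By odd reflection this is also true on the half space. Hence there is a free wave $\varphi$ on $\Omega_{\infty}$, with data in $C^{\infty}_{c}(\Omega_{\infty})$, whose energy product with $\widetilde u(T)$ has a nonzero limit as $T\to\infty$.

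Let $\varphi_{k}$ be the linear wave on $\Omega$ with the rescaled data of $\varphi$, and $\Phi_{k}=\DL\varphi_{k}+i\partial_{t}\varphi_{k}$. In the dilated variables, $\varphi_{k}(T)$ has support in a fixed ball and converges weakly to $\varphi(T)$ in the energy space. The energies converge as well, so the convergence is strong, and \eqref{eq:pair} follows.

To prove \eqref{eq:ext}, notice that $\|\DL\Phi_{k}\|\lesssim1/\tau_{k}$. Also $\|\one{\Lambda\le\epsilon/\tau_{k}}\Phi_{k}\|\lesssim\epsilon$, by the dual of Bernstein's inequality. So, up to an error $O(\epsilon)$ in $L^{2}$, we may keep a bounded number of pieces $\Pi_{\lambda,a}\Phi_{k}$ with $\lambda\sim1/\tau_{k}$ and $a\sim1$, the constants depending on $\epsilon$. The two data of $\varphi_{k}$ are $O(\tau_{k}^{3/2})$ and $O(\tau_{k}^{1/2})$ in $L^{1}_{x}L^{2}_{y}$. The kernel bound on each mode and Bernstein's inequality give $\|\DL^{-1}\Pi_{\lambda,a}\Phi_{k}(t)\|_{L^{\infty}}\lesssim t^{-1/2}$, while the $L^{2}$ norm is $O(\tau_{k})$. So the $L^{10}$ norm is $O(\tau_{k}^{1/5}t^{-2/5})$ and the $L^{6}$ norm is $O((\tau_{k}/t)^{1/3})$. This proves \eqref{eq:ext}.

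\emph{The case $\tau_{k}=\delta_{k}^{-2}\to\infty$.} Here (B) holds, with a fixed mode $j_{0}$, frequencies $\xi_{k}$ and, after a translation, $x_{0}=0$. Let $v_{k}=\omega_{j_{0}}'(\xi_{k})$ and $\gamma_{k}=(1-v_{k}^{2})^{-1/2}\to\gamma$. Each mode $j$ has velocity $v_{k}$ at the frequency $\lambda_{j}\gamma_{k}v_{k}$. We introduce
\begin{equation*}
  s=\delta_{k}^{2}t,\qquad z=\delta_{k}(x-v_{k}t),\qquad\theta_{k}=\gamma_{k}(t-v_{k}x)=\frac{s}{\gamma_{k}\delta_{k}^{2}}-\frac{\gamma_{k}v_{k}z}{\delta_{k}},
\end{equation*}
\begin{equation}\label{eq:frame}
  U_{k}=\delta_{k}^{1/2}e^{-i\theta_{k}\Lambda}W_{k}(s,z),\qquad u_{k}=\delta_{k}^{1/2}\widetilde u_{k}(s,z).
\end{equation}
This preserves the $L^{2}$ norm of $U_{k}$ and the $L^{5}L^{10}$ and spacetime $L^{6}$ norms of $u_{k}$. The equation becomes $(i\partial_{s}-H_{k})W_{k}=e^{i\theta_{k}\Lambda}\widetilde u_{k}^{5}$, where $H_{k}$ acts on the mode $j$ with the convex symbol
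\begin{equation*}
  \delta_{k}^{-2}\big(\omega_{j}(\lambda_{j}\gamma_{k}v_{k}+\delta_{k}\zeta)-\lambda_{j}\gamma_{k}-v_{k}\delta_{k}\zeta\big)\to\frac{\zeta^{2}}{2\gamma^{3}\lambda_{j}}\quad\text{in }C^{\infty}_{loc}.
\end{equation*}
Moreover $\widetilde u_{k}=\Re\,e^{-i\theta_{k}\Lambda}\widetilde W_{k}$, where $\widetilde W_{k,j}=\omega_{j}(\lambda_{j}\gamma_{k}v_{k}+\delta_{k}D)^{-1}W_{k,j}$. The last multipliers have kernels bounded in $L^{1}$.

By \eqref{eq:stable} and \eqref{eq:str}, $\widetilde u_{k}$ is bounded in $L^{5}L^{10}\cap L^{6}$ for $0\le s\le T$. So Lemma \ref{lem:comp} applies to each mode of $W_{k}$ and of $\widetilde W_{k}$. We obtain a function $W$ such that $W_{k}(s)\rightharpoonup W(s)$ for all $s\ge0$, and $W(0)\ne0$ by (B). The modes of $\widetilde W_{k}$ with $\lambda_{j}>\lambda$ are $O(1/\lambda)$ in $L^{2}$, so that $\widetilde W_{k}\to(\gamma\Lambda)^{-1}W$ in $L^{2}_{loc}$. By lower semicontinuity $(i\partial_{s}-\gamma^{-3}H)W\in L^{1}_{loc}L^{2}$. Hence $[W]\in L^{5}L^{10}\cap L^{6}$ locally in time, and by Sobolev embedding $e^{-i\theta_{k}\Lambda}\Lambda^{-1}W$ is bounded in $L^{6}$. It follows that
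\begin{equation*}
  \widetilde u_{k}-\gamma^{-1}\Re\,e^{-i\theta_{k}\Lambda}\Lambda^{-1}W\to0\quad\text{in }L^{5}_{loc}.
\end{equation*}
For $\alpha\ne0$ we have $e^{i\alpha\theta_{k}}\rightharpoonup0$. Approximating $W$ by finitely many modes, we deduce that each mode of $e^{i\theta_{k}\Lambda}\widetilde u_{k}^{5}$ converges in distributions to that of $\gamma^{-5}\NN(W)$. Thus $\gamma^{-1/2}W(\gamma^{3}s,z)$ is a nonzero solution of \eqref{eq:RS}.

By Theorem \ref{the:RS}, there is $g=g_{0}(z)\phi_{j}$, with $\widehat{g_{0}}\in C^{\infty}_{c}$, such that $\langle W(T),e^{-iT\gamma^{-3}H}g\rangle$ has a nonzero limit. Let $\Phi_{k}$ be the free wave which corresponds to $e^{-isH_{k}}g$ under \eqref{eq:frame}. Then \eqref{eq:pair} holds. Van der Corput's lemma gives $\|\DL^{-1}\Phi_{k}(t)\|_{L^{\infty}}\lesssim(\delta_{k}t)^{-1/2}$, and interpolation with the $L^{2}$ bound gives \eqref{eq:ext}.

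\emph{The case $\tau_{k}\to\tau\in(0,\infty)$.} We translate the point of concentration to $x=0$. Then $U_{k}(t)\rightharpoonup U_{\infty}(t)$ locally uniformly in $t$, where $u_{\infty}$ is a solution by \eqref{eq:stable}. It has energy at most $E_{c}$, and it is nonzero by (A) or (B). For a fixed free wave $\Phi$, the norm $\|\DL^{-1}\Phi(t)\|_{L^{6}}$ tends to $0$, by density and dispersion. Hence, if $u_{\infty}$ had finite $S$ norm, it would scatter to a free wave $\Phi$ of the same energy. Then $\Phi_{k}=\Phi$ would satisfy \eqref{eq:pair} and \eqref{eq:ext}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the:wire}]
Take solutions of energy at most $E_{c}+1/k$ on $2k+1$ consecutive elementary intervals. Apply Proposition \ref{pro:conc} on each interval, and let $\tau_{k}$ be the smallest of the scales. We move the corresponding time to $0$ and, reversing time if necessary, assume that at least $k$ intervals follow. All intervals have length at least $c\tau_{k}$, so \eqref{eq:stable} holds. Proposition \ref{pro:limit} gives a solution $u$ on $[0,\infty)$ with $E(u)\le E_{c}$ and infinite $S$ norm.

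Divide $[0,\infty)$ into elementary intervals $I_{i}$ for $u$, with times of concentration $t_{i}$ and scales $\tau_{i}\lesssim|I_{i}|$. We apply Proposition \ref{pro:limit} to translates of $u$ in order to show that $\tau_{i}\sim|I_{i}|\sim1$.

(a) \emph{We have $\inf\tau_{i}>0$.} Otherwise there are indices $i\to\infty$ with $\tau_{i}=\min_{i'\le i}\tau_{i'}\to0$. The solutions $u(t_{i}-t)$ on $[0,t_{i}]$ then satisfy \eqref{eq:stable}, which contradicts the proposition.

(b) \emph{For each $k$, the lengths $|I_{i+1}|$ with $\tau_{i}\le k$ are bounded.} By (a), the solutions $u(t_{i}+t)$ with $\tau_{i}\le k$ satisfy \eqref{eq:stable}. If $|I_{i+1}|\to\infty$ along a sequence of them, their limit has $S$ norm at most $2$, which is impossible.

(c) \emph{We have $\sup\tau_{i}<\infty$.} Suppose not, and let $k\ge\max(\tau_{0},1)$. By (b) there is $B_{k}\ge1$ such that $\tau_{i}\le k$ implies $\tau_{i+1}\le B_{k}$. Choose $i''$ with $\tau_{i''}>kB_{k}$, and let $i'$ be the last index before $i''$ with $\tau_{i'}\le k$. Let $i_{k}$ minimize $\tau_{i}$ for $i'<i\le i''$. Then $k<\tau_{i_{k}}\le B_{k}$. The intervals from $I_{i_{k}}$ to $I_{i''}$ have length $\gtrsim\tau_{i_{k}}$, and the last one has length $\gtrsim k\tau_{i_{k}}$. So $u(t_{i_{k}}+t)$ satisfies \eqref{eq:stable} while $\tau_{i_{k}}\to\infty$, a contradiction.

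Thus $\tau_{i}\sim|I_{i}|\sim1$. By Proposition \ref{pro:limit}, every sequence of solutions $u(t_{i}+t)$ has, after translations in $x$, a nonzero solution as a weak limit point. By uniqueness this limit does not vanish on $[0,1]$. Hence $\int_{t_{i}}^{t_{i}+1}\int_{\Omega}u^{6}\gtrsim1$ for all $i$, which contradicts Lemma \ref{lem:mean}.
\end{proof}

\begin{remark}\label{rem:strip}
Taking $Y=[0,d]\times S^{1}$ and data independent of the last variable, we see that Theorem \ref{the:wire} also holds on the flat strip $\R\times(0,d)$.
\end{remark}

\section{Scattering on repulsive waveguides}\label{sec:rep}

In this section $\Omega\subset\R^{2}$ is repulsive, has straight ends, and is not a flat strip. Since $H^{1}_{0}(\Omega)\subset L^{10}$, all solutions of \eqref{eq:NLW} are global. We first estimate the part of the local energy that is not affected by Remark \ref{rem:trap}. The proof adapts to the nonlinear equation the multipliers used for the resolvent in \cite{DR,CD}.

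\begin{lemma}\label{lem:local}
Every solution satisfies $\int_{\R}\int_{\Omega\cap\{|x|\le M+2\}}(u^{2}+u_{x}^{2})\lesssim E(u)$.
\end{lemma}

\begin{proof}
By approximation we may assume $u(t)\in H^{2}$. We extend $u$ by zero outside $\Omega$ and work on a bounded time interval. For a vector field $Z$, multiplying \eqref{eq:NLW} by $Z\cdot\nabla u+\frac12u\dv Z$ gives
\begin{equation}\label{eq:mult}
  \iint\Big(\sum\partial_{k}Z_{l}\,\partial_{k}u\,\partial_{l}u-\frac{u^{2}}4\Delta\dv Z+\frac{u^{6}}3\dv Z\Big)-\frac12\iint_{\partial\Omega}Z\cdot\nu\,|\partial_{\nu}u|^{2}=O_{Z}(E).
\end{equation}
First take $Z=(a(x),0)$ with $a=Rx/(R+|x|)$ and $R\ge M+2$. Expanding the square in $\int_{0}^{\infty}(R+x)^{-2}(f'-\frac{3f}{2(R+x)})^{2}\ge0$, and doing the same for $x<0$, we find
\begin{equation*}
  \frac14\int a'''f^{2}\le\frac23\int a'f'^{2}+\frac{f(0)^{2}}R,
\end{equation*}
where $a'''$ includes a point mass at $0$. Since $a\nu_{x}\le0$, \eqref{eq:mult} yields
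\begin{equation}\label{eq:D}
  \mathcal D:=\iint a'u_{x}^{2}+\iint_{\partial\Omega}|a\nu_{x}||\partial_{\nu}u|^{2}\le C_{R}E+\frac3R\mathcal T,\qquad\mathcal T:=\iint u(t,0,y)^{2}dydt.
\end{equation}
It is enough to prove $\mathcal T\le C(E+\mathcal D)$ with $C$ independent of $R$. Then $\mathcal D+\mathcal T\lesssim E$ for large $R$, and the lemma follows by integration along horizontal lines.

By repulsivity, the sections $\Omega_{x}=\{y:(x,y)\in\Omega\}$ increase as $x$ moves away from $0$. The section $\Omega_{0}$ has finitely many components, and if it is empty there is nothing to prove. Let $(\alpha_{-},\alpha_{+})$ be one of them, and let $(h_{-}(x),h_{+}(x))$ be the component of $\Omega_{x}$ containing it. The connected set $\Omega$ strictly contains the strip $\R\times(\alpha_{-},\alpha_{+})$. So one side of the strip, say $y=\alpha_{+}$, meets $\partial\Omega$ without being contained in it. At a boundary point of the contact set, $\partial\Omega$ is tangent to this line, and nearby it is the graph of the nonconstant smooth function $h_{+}$. Thus $h_{+}'\ne0$ on some compact interval $J\subset[-M,M]\setminus\{0\}$. By Sard's theorem we can shrink $J$ so that $h_{-}$ is smooth there as well.

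Let $0\le\zeta\in C^{\infty}_{c}(J)$ be nonzero, and let $\Omega'=\{x\in J,\ h_{-}<y<h_{+}\}$. We use \eqref{eq:mult} on $\Omega'$ with $Z=(0,\zeta(x)^{2}(y-h_{-}(x)))$, for which $\dv Z=\zeta^{2}\ge0$. The boundary term vanishes on the lower graph. On the upper graph $|a\nu_{x}|\gtrsim1$, so it is $O(\mathcal D)$ there. We integrate by parts once in the term $(\zeta^{2})''u^{2}$. With spacetime $L^{2}$ norms over $\Omega'$, we obtain
\begin{equation*}
  \|\zeta u_{y}\|_{L^{2}}^{2}\lesssim E+\mathcal D+(\|\zeta u_{y}\|_{L^{2}}+\|\zeta u\|_{L^{2}})\mathcal D^{1/2}.
\end{equation*}
Poincar\'e's inequality in $y$ now gives $\|\zeta u\|_{L^{2}}^{2}\lesssim E+\mathcal D$. Integrating $u_{x}$ from $J$ to $x=0$, we bound the part of $\mathcal T$ over $(\alpha_{-},\alpha_{+})$ by $C(E+\mathcal D)$.
\end{proof}

The Gagliardo-Nirenberg inequality, optimized under $(x,y)\mapsto(sx,y/s)$, reads $\|f\|_{L^{10}(\R^{2})}^{5}\lesssim\|f_{x}\|^{2}\|f_{y}\|^{2}\|f\|$. Applying it to a cutoff of $u$ and using Lemma \ref{lem:local}, we get
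\begin{equation}\label{eq:interior}
  \|u\|_{L^{5}(\R;L^{10}(|x|\le M+1))}\le C(E).
\end{equation}
In the ends we want to use Remark \ref{rem:strip}. Cutting off the solution produces an error in $L^{2}_{t}L^{2}$, and because of trapping the smoothing estimate for such errors loses half a derivative. The next lemma makes up for the loss by using an energy bound.

\begin{lemma}\label{lem:glue}
On the strip $\R\times(0,d)$, let $z_{tt}-\Delta z+m^{2}z=F$ for $t\in I=[t_{0},t_{1}]$, with zero data at $t_{0}$. Assume that $F$ is odd in $x$ and supported in $|x|\le1$. Then, with $Z=\DL z+iz_{t}$,
\begin{equation*}
  \|z\|_{S(I)}\lesssim\|F\|_{L^{2}L^{2}}^{2/3}\Big(\|F\|_{L^{2}L^{2}}+\sup_{I}\|Z\|\Big)^{1/3}.
\end{equation*}
\end{lemma}

\begin{proof}
Here $\Lambda$ refers to the interval $(0,d)$, and a subscript $N$ denotes the projection on $N\le\DL<2N$. By \eqref{eq:str1} with $b\sim N^{3}/\lambda_{j}^{2}$ and the embedding $D(\Lambda^{2/5})\subset L^{10}(0,d)$,
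\begin{equation*}
  \|\DL^{-1}e^{-it\DL}f_{N}\|_{S(\R)}\lesssim N^{-2/5}\|f\|.
\end{equation*}
For $|x|\le1$ we have $\sin^{2}(x\xi)/|\omega_{j}'(\xi)|\le\omega_{j}(\xi)$. Hence, for odd $f$, Plancherel's theorem in time gives $\|e^{-it\DL}f_{N}\|_{L^{2}(\R;L^{2}(|x|\le1))}\lesssim N^{1/2}\|f\|$. By duality and \cite{CK01}, on any interval $J\subseteq I$ with left endpoint $t_{J}$,
\begin{equation*}
  \|z_{N}\|_{S(J)}\lesssim N^{-2/5}\big(\|Z(t_{J})\|+N^{1/2}\|F\|_{L^{2}(J;L^{2})}\big).
\end{equation*}
With $J=I$ this gives $\|z_{N}\|_{S(I)}\lesssim N^{1/10}\|F\|_{L^{2}L^{2}}$. Alternatively, divide $I$ into about $N$ intervals on which $F$ has equal norms, and sum the fifth powers. This gives $\|z_{N}\|_{S(I)}\lesssim N^{-1/5}(\sup\|Z\|+\|F\|_{L^{2}L^{2}})$. We sum the smaller of the two bounds over dyadic $N$.
\end{proof}

Consider one of the ends, with coordinates chosen so that it is $(0,\infty)\times(0,d)$. Let $\zeta(x)$ be smooth, vanishing near $0$ and equal to $1$ for $x\ge1$. Let $w$ be the odd extension of $\zeta u$ to the whole strip. Then
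\begin{equation*}
  w_{tt}-\Delta w+m^{2}w+w^{5}=F+F',
\end{equation*}
where $F$ and $F'$ are the odd extensions of $-2\zeta'u_{x}-\zeta''u$ and $(\zeta^{5}-\zeta)u^{5}$. By Lemma \ref{lem:local} and \eqref{eq:interior}, we can divide the time axis into $C(E,\epsilon)$ intervals on which $\|F\|_{L^{2}L^{2}}+\|F'\|_{L^{1}L^{2}}\le\epsilon$. The energy of $w(t)$ is at most $CE$. Let $B$ be the bound given by Remark \ref{rem:strip} for solutions of at most this energy.

Suppose that $I=[t_{0},t_{1}]$ is contained in one of these intervals and $\|w\|_{S(I)}\le B+2$. Let $z$ be as in Lemma \ref{lem:glue}. The function $w-z$ solves the linear equation with source $F'-w^{5}$, which is bounded in $L^{1}L^{2}$. Hence $\sup_{I}\|Z\|\le C(E)$, and the lemma gives $\|z\|_{S(I)}\le C(E)\epsilon^{2/3}$. So $w-z$ solves \eqref{eq:NLW} up to an error of size $C(E)\epsilon^{2/3}$ in $L^{1}L^{2}$, and has the same data as $w$ at $t_{0}$. For $\epsilon=\epsilon(E)$ small, stability gives $\|w\|_{S(I)}\le B+1$. By continuity in $t_{1}$, this bound holds on each interval of the partition.

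Adding the ends and \eqref{eq:interior}, we obtain \eqref{eq:main}. Then $u^{5}\in L^{1}(\R;L^{2}(\Omega))$, and \eqref{eq:scat} follows from Duhamel's formula on $\Omega$. Together with Remark \ref{rem:strip}, which covers the flat strip, this establishes our last result.

\begin{theorem}\label{the:rep}
Let $\Omega\subset\R^{2}$ be a repulsive waveguide with straight ends, as in Definition \ref{def:rep}, and let $m\ge0$. For all real data in $H^{1}_{0}(\Omega)\times L^{2}(\Omega)$, the Dirichlet solution of \eqref{eq:NLW} satisfies \eqref{eq:main}, and \eqref{eq:scat} holds for two Dirichlet solutions $u^{\pm}$ of the linear equation on $\Omega$.
\end{theorem}

\end{document}
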